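\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\mf#1{\mathfrak{#1}}
\def\mc#1{\mathcal{#1}}
\def\tx#1{\mathrm{#1}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\OO{\mathcal{O}}
\def\FF{\mathcal{F}}
\def\ba{\mathbf{a}}
\def\bT{\mathbf{T}}
\def\bg{\mathbf{g}}
\def\bc{\mathbf{c}}
\def\<{\langle}
\def\>{\rangle}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{cns}[thm]{Construction}
\numberwithin{equation}{subsection}

\begin{document}

\begin{center}
{\large\sc Non-quasi-split symmetric spaces and the fundamental lemma}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove an endoscopic fundamental lemma for the tangent space of every unramified symmetric space over a $p$-adic field, for $p$ outside an explicit finite set. The space need not be quasi-split. Its regular elements may thus be singular in the ambient Lie algebra, and their stabilizers may be non-abelian and disconnected.

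The endoscopic spaces are symmetric spaces of maximal rank subgroups of the dual group. The unit function transfers to the unit function times the absolute value of a Pfaffian. The transfer factor depends on no auxiliary data. It is obtained by pairing, over the field $F((u))$, two copies of the invariant that measures the position of an element relative to a pinning.

The proof is local. It expresses an orbital integral with arbitrary stabilizer as an average of class numbers of tori over a two-dimensional local ring, and then applies arithmetic duality.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field with ring of integers $\OO$, and let $G$ be a reductive $\OO$-group with an involution. Write $K$ for the group of fixed points and $\mf{g}=\mf{k}\oplus\mf{p}$ for the eigenspace decomposition. If $X\in\mf{p}(F)$ is regular semi-simple in $\mf{p}$, with stabilizer $M\subset K$, then the rational orbits $X_b$ in its stable class, over all pure inner forms, are indexed by $b\in H^1(F,M)$. In order to stabilize the relative trace formula of $G/K$ one must understand the sums
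\[ \sum_b\kappa(b)\,O(X_b), \]
where $\kappa$ is a character of $H^1(F,M)$ and $O$ is the orbital integral of the characteristic function of $\mf{p}(\OO)$.

When the symmetric space is a group, this is the fundamental lemma proved by Ng\^o \cite{Ngo}. Leslie \cite{Les24} has proposed a theory of endoscopy for general symmetric spaces. Its fundamental lemma has been proved for $\tx{U}_{2n}/\tx{U}_n\times\tx{U}_n$ by Leslie \cite{Les19} and for $\tx{U}_{2n}/\tx{Res}\,\tx{GL}_n$ by Hameister and Leslie \cite{HL}; see also \cite{LXZ}. In all these cases $M$ is a torus. The general case presents three further difficulties.
\begin{enumerate}
\item If the space is not quasi-split, $X$ is singular in $\mf{g}$ and $M$ is not abelian. The corresponding Hitchin fibers are then not abelian either \cite{HiS}, while the geometric proofs rest on abelian fibrations.
\item The group $M$ is often disconnected, as for $\tx{SO}_{r+s}/\tx{S}(\tx{O}_r\times\tx{O}_s)$ and $E_8/E_7A_1$. Then $\kappa$ need not come from an element of a complex dual torus.
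\item One needs a general transfer factor, and a candidate for the transfer of the unit function.
\end{enumerate}

This paper resolves all three. Its starting point is Kaletha's analysis of transfer factors \cite{Kal}. Following Kottwitz \cite{Kot99}, he isolates a cohomological invariant $\tx{inv}(\tx{pin},-)$ that is intrinsic to $G$, and suggests that it has uses beyond its pairing with an endoscopic element. We find that over $F((u))$ it can be paired with a second invariant of the same kind, and that this pairing is the required transfer factor.

Let $\check G$ be the group \emph{over $\OO$} whose root datum is dual to that of $G$. The partner of $X$ is an element $\check X$ of a symmetric space $\check{\mf{p}}$ of a maximal rank subgroup of $\check G$, with stabilizer $\check M$. The following is an informal version of Theorem \ref{thm:main}.

\begin{thm*}
Assume that $p$ is prime to $2$, to the order of the Weyl group, and to the splitting degree of $G$. Let $\kappa$ be a character of $H^1(F,M)$. Either $\sum_b\kappa(b)O(X_b)=0$, or $\kappa$ is attached to a partner $\check X$. For every such partner,
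\[ \Delta(X,\check X)\sum_b\kappa(b)\,O(X_b)=|\pi_0(\check M)(F)|\sum_c\check\kappa(c)^{-1}\,O(\check X_c). \]
Here $c$ runs over the image of $H^1(F,\check M^\circ)$ in $H^1(F,\check M)$, and $O(\check X_c)$ is the integral over an orbit of the function $|\delta|^{1/2}1_{\check{\mf{p}}(\OO)}$, for an explicit determinant $\delta$.
\end{thm*}

The character $\check\kappa$ depends only on the stable class of $X$, and is trivial when $M$ has finite center. We take $G$ with connected center and simply connected derived subgroup. Every unramified symmetric pair arises from such a group, up to central factors (Remark \ref{rem:all}).

The weight $|\delta|^{1/2}$ is the absolute value of a Pfaffian. In the group case it is the usual quotient of Weyl discriminants. For spaces that are not quasi-split it is in general not constant on orbits (Example \ref{exa:so}).

The transfer factor is defined as follows. Choose matching regular semi-simple elements $Y$ and $\check Y$ in the derived Lie algebras of the centralizers of $X$ and $\check X$. Then
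\[ \Delta(X,\check X)=\big\<\tx{inv}(\tx{pin},\sqrt u\,X+uY),\ \tx{inv}(\tx{pin},\sqrt u\,\check X+u\check Y)\big\>. \]
The two elements in this formula are regular semi-simple in twisted forms of $\mf{g}$ and $\check{\mf{g}}$ over $F((u))$. Their centralizers are dual tori, and over this field the groups $H^1$ of dual tori are in duality. We show that $Y$ and $\check Y$ do not affect the result.

The same deformation drives the proof. A random power series $A=\sqrt u\,X+\dots$ with integral coefficients is regular, even when $X$ is not. Its centralizer is a torus over the fraction field of $\OO[[u]]$. The series with the same invariants as $A$ are counted, up to conjugacy, by a class group of this torus. We prove that $O(X)$ is an average of such counts (Proposition \ref{pro:avg}); the weight $|\delta|^{1/2}$ appears there as a Jacobian. The theorem then holds before averaging, because dual tori have equal class numbers and obey a reciprocity law (\S\ref{sec:tori}).

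Several ideas are borrowed. Groechenig, Wyss, and Ziegler \cite{GWZ} derived Ng\^o's geometric stabilization from Tate duality for the dual Hitchin fibers of $G$ and $\check G$ (cf.\ \cite{DP}). They matched characters on one side with actions of roots of unity on the other, and we do the same on a local surface. The description of gradings by twisted loop algebras goes back to Kac, cf.\ \cite{RY}. Identities of Fourier type for orbits with finite stabilizers appear in the reflection theorems of O'Dorney \cite{OD}. The auxiliary torus in Lemma \ref{lem:indep} is modelled on \cite[\S3.4]{LS}.

We close by stating the limits of the result. It concerns the tangent space and the unit function. We do not prove smooth transfer, and we do not compare $\Delta$ with the explicit factors of \cite{Les19,HL}. Nor do we address the functorial transfer of representations expected in \cite{Kal}.

\section{Tori over a two-dimensional local ring}\label{sec:tori}

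Let $F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$ of order $q$. Set $R=\OO[[u]]$ and $\mf{m}=(\varpi,u)$. The scheme $U=\tx{Spec}\,R\smallsetminus\{\mf{m}\}$ is a Dedekind scheme. Let $o\in U$ be the point $u=0$ and let $V=U\smallsetminus\{o\}$. The completed local ring at $o$ is $F[[u]]$, with fraction field $\FF=F((u))$.

\subsection{N\'eron models and their duals}

All tori in this section are assumed to split over a Galois extension of degree prime to $p$. The \emph{dual} of a torus $\bT$ is the torus $\check\bT$ over the same field with $X_*(\check\bT)=X^*(\bT)$. There is an isogeny $\bT\to\check\bT$ of degree prime to $p$. Indeed, a $\Z_{(p)}$-lattice for a group of order prime to $p$ is determined by its character.

Let $\bT$ be a torus over the fraction field of $R$, and let $\tilde R$ be the normalization of $R$ in its splitting field. The ring $\tilde R$ is Cohen--Macaulay, hence free over $R$. The Galois invariants in $\tx{Res}_{\tilde R/R}(X_*(\bT)\otimes\mathbb{G}_m)$ therefore form a smooth affine $R$-group $\mc{N}$. Over $U$ it is the N\'eron model of finite type, cf.\ \cite{Edi}.

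\begin{dfn}
A \emph{model} of $\bT$ is an open subgroup $\mc{J}\subset\mc{N}_U$ that has the full fiber at the closed points in some set $\Sigma$, and connected fiber at the others. The \emph{dual model} $\mc{J}^\dagger$ is the model of $\check\bT$ defined by the complement of $\Sigma$. We set
\[ \tx{vol}(\mc{J})=q^{-\dim\bT}\,[\mc{J}(U):\ker(\mc{N}(R)\to\mc{N}(k))],\qquad h(\mc{J})=|H^1(U,\mc{J})|/\tx{vol}(\mc{J}). \]
\end{dfn}

For $\ell\neq p$ let $T_\ell\mc{J}$ be the constructible $\Z_\ell$-complex on $U$ whose reduction modulo $\ell^n$ is the complex $\ell^n:\mc{J}\to\mc{J}$ in degrees $0,1$. Let $Y$ be $U$, $V$, or the spectrum of $F[[u]]$ or $\FF$. Kummer theory gives the exact sequences
\begin{equation}\label{eq:kum}
0\to H^{i-1}(Y,\mc{J})^\wedge_\ell\to H^i(Y,T_\ell\mc{J})\to T_\ell H^i(Y,\mc{J})\to0,
\end{equation}
whose last term is torsion-free, and the surjection
\begin{equation}\label{eq:kum2}
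H^1(Y,T_\ell\mc{J}\otimes^L\Q_\ell/\Z_\ell)\to H^1(Y,\mc{J})[\ell^\infty].
\end{equation}
Write $\mathbb{D}=R\mc{H}om(-,\Z_\ell(2))$.

\begin{lem}\label{lem:dual}
The duality of the generic fibers extends to an isomorphism $\mathbb{D}T_\ell\mc{J}=T_\ell\mc{J}^\dagger$.
\end{lem}
\begin{proof}
Let $i$ be the inclusion of a closed point $v$, with strict henselization $\OO_v$ and fraction field $K_v$. The higher cohomology of $\bT$ over $K_v$ is $p$-primary. Hence $i^!T_\ell\mc{J}$ is the $\ell$-adic completion of the finitely generated group $\bT(K_v)/\mc{J}(\OO_v)$, placed in degree $2$. The stalk $i^*T_\ell\mc{J}$ lies in degrees $0,1$, and its $H^1$ is the $\ell$-part of $\pi_0(\mc{J}_v)$. Thus:
\begin{enumerate}
\item For $v\notin\Sigma$, the stalk is in degrees $\le0$ and the costalk is in degrees $\ge2$.
\item For $v\in\Sigma$, the stalk is in degrees $\le1$ with torsion $H^1$, and the costalk is in degrees $\ge2$ with torsion-free $H^2$.
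\end{enumerate}
These conditions characterize the two intermediate extensions of \cite[\S3.3]{BBD}, and $\mathbb{D}$ exchanges them.
\end{proof}

\begin{fct}\label{fct:dual}
Let $\mc{L}$ be a constructible $\Z_\ell$-complex on $U$, and let $\bar U$ be the punctured spectrum of the strict henselization of $R$.
\begin{enumerate}
\item The complex $R\Gamma(\bar U,\mc{L})$ is perfect, with $\Z_\ell$-dual $R\Gamma(\bar U,\mathbb{D}\mc{L})[3]$. Consequently $R\Gamma(U,\mc{L})$ is perfect, with dual $R\Gamma(U,\mathbb{D}\mc{L})[4]$.
\item The complex $R\Gamma(\FF,\mc{L})$ is perfect, with dual $R\Gamma(\FF,\mathbb{D}\mc{L})[3]$. This holds for every $\ell$-adic lattice over $\FF$. Under these dualities, connecting maps of localization sequences are adjoint to restriction maps, up to sign.
\end{enumerate}
\end{fct}
\begin{proof}[References]
Part (1) is Grothendieck's local duality \cite[Exp.\ XVII]{ILO} together with duality for $k$; see also \cite{Sai}. Part (2) combines duality for the inertia group of $\FF$ with Tate duality for $F$.
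\end{proof}

\subsection{Class numbers}

\begin{pro}\label{pro:class}
The groups $H^i(U,T_\ell\mc{J})$ and $H^1(U,\mc{J})$ are finite, and $h(\mc{J})=h(\mc{J}^\dagger)$.
\end{pro}
\begin{proof}
Let $\tilde U$ be the punctured spectrum of $\tilde R$, and choose a resolution of $\tx{Spec}\,\tilde R$ with exceptional curve $C$. The intersection matrix of $C$ is negative definite \cite{Lip}. So the geometric $H^1$ of $\tilde U$ with $\Q_\ell$-coefficients equals that of $C$, and has weights $0$ and $1$.

The sheaf $T_\ell\mc{J}\otimes\Q_\ell$ is a summand of a sum of copies of the direct image of $\Q_\ell(1)$ from $\tilde U$. Its $H^0$ and $H^1$ on $\bar U$ therefore have negative weights. By duality its $H^2$ and $H^3$ have positive weights. Thus $1$ is not an eigenvalue of Frobenius, and $H^i(U,T_\ell\mc{J})$ has finite order $h^i$.

The group $\tx{Pic}(\tilde U)$ is finite, cf.\ \cite{Sai}. Indeed, on the resolution the line bundles of multidegree zero form a finite group, because $k$ is finite, and the multidegrees of the components of $C$ span a subgroup of finite index. Multiplication on $\mc{N}$ by the splitting degree $e$ factors through the restriction of scalars, so $eH^1(U,\mc{N})$ is finite. The $e$-torsion is finite by constructibility. Hence $H^1(U,\mc{N})$ is finite, and so is $H^1(U,\mc{J})$.

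By \eqref{eq:kum}, $h^0=1$ and the $\ell$-part of $h(\mc{J})$ is $h^2/h^1$. By Lemma \ref{lem:dual} and Fact \ref{fct:dual}, the group $H^i(U,T_\ell\mc{J}^\dagger)$ has order $h^{5-i}$. The $\ell$-part of $h(\mc{J})/h(\mc{J}^\dagger)$ is therefore the Euler characteristic $h^2h^4/h^1h^3$. This number is computed by the determinants of $1-\tx{Frob}$ on the cohomology of $\bar U$, so it depends only on $T_\ell\mc{J}\otimes\Q_\ell$. That sheaf is isomorphic to $T_\ell\mc{J}^\dagger\otimes\Q_\ell$. The number thus equals its own inverse, and is $1$.

The $p$-parts of $h(\mc{J})$ and $h(\mc{J}^\dagger)$ agree because there is an isogeny of degree prime to $p$, and all component groups have order prime to $p$.
\end{proof}

\subsection{Reciprocity}

Let $\bT$ be a torus over $\FF$. The group $H^1(\FF,\bT)$ is finite of order prime to $p$. By \eqref{eq:kum} its $\ell$-part is the torsion subgroup of $H^2(\FF,T_\ell\bT)$. The $\ell$-part of $H^1(\FF,\check\bT)$ is the quotient of $H^1(\FF,\check\bT[\ell^\infty])$ by its maximal divisible subgroup. Fact \ref{fct:dual}(2) therefore gives a perfect pairing
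\begin{equation}\label{eq:pair}
\<-,-\>:H^1(\FF,\bT)\times H^1(\FF,\check\bT)\to\Q/\Z\subset\mathbb{C}^\times,
\end{equation}
cf.\ \cite{HaS}. The same cup product is defined for any two tori with an invariant bilinear form on their cocharacter lattices, and is functorial in this datum.

Let $T$ be an $F$-torus with an involution, and let $T^+$ be the group of fixed points. Let $\bT$ be the twist of $T$ along $\FF(\sqrt u)/\FF$. The special fiber of its N\'eron model $\mc{N}$ is an extension of $T^+$ by a vector group. Hence $H^1(F[[u]],\mc{N})=H^1(F,T^+)$, and likewise for the identity components.

\begin{pro}\label{pro:rec}
In each of the following cases the images of the two groups are exact annihilators of each other under \eqref{eq:pair}.
\begin{enumerate}
\item $H^1(F,T^+)$ and $H^1(F,\check T^{+\circ})$, for an $F$-torus $T$ with involution.
\item $H^1(V,\mc{J})$ and $H^1(V,\mc{J}^\dagger)$, for a model $\mc{J}$.
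\end{enumerate}
\end{pro}
\begin{proof}
In (1) take $Y=\tx{Spec}\,F[[u]]$ and $\mc{J}=\mc{N}$. In (2) take $Y=V$. Consider the restriction map
\[ r:H^2(Y,T_\ell\mc{J})\to H^2(\FF,T_\ell\bT). \]
In the localization sequence it is followed by a map to a group $H^3$, with supports in $o$ in case (1), and with coefficients in the extension by zero to $U$ in case (2). This group is Pontryagin dual to $H^1(Y,T_\ell\mc{J}^\dagger\otimes^L\Q_\ell/\Z_\ell)$. This follows from Lemma \ref{lem:dual}, using Tate duality for $F$ in case (1) and Fact \ref{fct:dual} in case (2). In view of \eqref{eq:kum2}, an $\ell$-primary element of $H^1(\FF,\bT)$ annihilates $H^1(Y,\mc{J}^\dagger)$ if and only if it lies in the image of $r$.

It remains to see that such an element comes from $H^1(Y,\mc{J})$. This group is finite, so by \eqref{eq:kum} it is enough to show that $\ker r$ is torsion. In (1), $r\otimes\Q_\ell$ is the inflation map from $F$ to $\FF$ for a direct summand of the coefficients. It is injective because the map of Galois groups has a section. In (2), $\ker r$ lies in the image of $H^2(U,T_\ell\mc{J})$, which is finite.
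\end{proof}

\section{Symmetric spaces and transfer factors}

\subsection{Notation and review of regular centralizers}

Let $G$ be a pinned reductive $\OO$-group whose center is a torus and whose derived subgroup is simply connected. Let $\theta_0$ be a pinned automorphism with $\theta_0^2=1$. Let $\check G$ be the pinned $\OO$-group with the dual root datum and the dual actions of Frobenius and $\theta_0$. It satisfies the same conditions.

Let $\Gamma$ be the group of automorphisms of the root datum generated by Frobenius, $\theta_0$, and the Weyl group $W$. \emph{We assume $p\nmid2|\Gamma|$.} Fix a $\Gamma$-equivariant map $X_*\to X^*$ that is an isomorphism at $p$. It identifies the universal Cartan subalgebras $\mf{t}$ of $G$ and $\check G$, hence also the affine spaces $\mf{c}=\mf{t}/W$ and their discriminant divisors. Under our assumption $\mf{g}$ carries a perfect pairing invariant under $G$ and $\theta_0$.

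We use the following from \cite[\S\S1--2]{Ngo}; see \cite[\S4]{BC} for a general base.

\begin{fct}\label{fct:reg}\
\begin{enumerate}
\item The Chevalley map $\chi:\mf{g}\to\mf{c}$ is smooth on the regular locus. The discriminant divisors of $\mf{c}$ and $\mf{g}$ have geometrically reduced fibers.
\item The pinning determines a $\theta_0$-equivariant Kostant section $\epsilon:\mf{c}\to\mf{g}$. It satisfies $\epsilon(t^2\cdot a)=t^2\tx{Ad}(2\rho^\vee(t))\epsilon(a)$.
\item The centralizer $J$ of $\epsilon$ is smooth and commutative. Pairs consisting of a $G$-torsor and a regular section of its adjoint bundle with invariant $a$ are equivalent to $J_a$-torsors.
\item Let $T_0$ be the universal maximal torus. Then $J$ is the open subgroup of $(\tx{Res}_{\mf{t}/\mf{c}}T_0)^W$ defined by the conditions $\alpha\neq-1$ along the wall of each root $\alpha$.
\end{enumerate}
\end{fct}

We write $\tx{inv}(\tx{pin},A)$ for the class of the torsor that (3) attaches to a regular element $A$, as in \cite[\S4.1]{Kal}.

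Fix a multiple $d$ of $2|\Gamma|$ that is prime to $p$, and set
\[ \mu=\mu_{2d},\qquad w=z^d,\qquad u=w^2. \]
The group $\mu$ acts on $z$ by multiplication. It acts on $G$ through $\zeta\mapsto\zeta^d\in\{\pm1\}$, with $-1$ acting as $\theta_0$. A superscript $+$ denotes fixed points of $\mu$. A $\mu$-equivariant object over $F$ gives one over $F((z))$, which descends to $\FF$. We denote the result by the corresponding bold letter.

Since $\mu$ is linearly reductive, invariant points of smooth equivariant schemes lift along nilpotent thickenings. In particular, equivariant tori, and equivariant torsors under a smooth constant group, over $F[[z]]$ or $\OO[[z]]$, are pulled back from $z=0$.

\subsection{Regular elements and orbital integrals}

A \emph{grading} is a $\mu$-equivariant $G$-torsor $\theta$ over $F$ or over $\OO$. We again write $\mf{g}$ for its adjoint bundle, which decomposes as $\bigoplus_{i\in\Z/2d}\mf{g}_i$. Let $K_\theta$ be its automorphism group and let $\mf{p}_\theta=\mf{g}_d$. Then $\mf{g}_0\oplus\mf{g}_d$ is a symmetric pair. It is the Lie algebra of the centralizer of $\mu_d$, a reductive subgroup of maximal rank. For $X\in\mf{p}_\theta$ we define
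\[ \delta(X)=\prod_{-d<i<0}\det(\tx{ad}\,X:\mf{g}_i\to\mf{g}_{i+d}). \]
If $\theta$ is defined over $\OO$ and these maps are invertible over $F$, then $|\delta(X)|$ is well-defined, using $\OO$-bases. When $\mu_d$ acts trivially on $\mf{g}$, the grading defines an involution of $G$, and $\delta=1$.

\begin{rem}\label{rem:all}
Every involution of a simply connected semi-simple $\OO$-group $G_\tx{sc}$ arises in this way. Let $\theta_0$ be its pinned part. The involution is then a grading of the adjoint group. The obstruction to lifting it lies in the equivariant $H^2$ of the center $Z_\tx{sc}$. It dies after enlarging $d$ and passing to an unramified extension $\OO'$ of degree prime to $p$. Embed $Z_\tx{sc}$ in $Z'=\tx{Res}_{\OO'/\OO}T_\tx{sc}$, where $T_\tx{sc}$ is the pinned maximal torus. By Shapiro's lemma the grading lifts to $G=(G_\tx{sc}\times Z')/Z_\tx{sc}$.
\end{rem}

\begin{dfn}
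A \emph{relatively regular element} consists of a grading $\theta$ over $F$ and a semi-simple $X\in\mf{p}_\theta(F)$, such that $\mu$ acts trivially on the derived subgroup of the centralizer $L_X$ of $X$.
\end{dfn}

For an involution these are exactly the elements that are regular semi-simple in $\mf{p}$. The stabilizer of $X$ in $K_\theta$ is $M=L_X^+$, and it contains $L_{X,\tx{der}}$. Twisting by $b\in H^1(F,M)$ produces the elements $X_b$ of the stable class of $X$.

The group $L_X$ is a twisted Levi subgroup, so its center is a torus and its derived subgroup is simply connected. By Kneser's theorem \cite[\S6.4]{PR} the map $H^1(F,M)\to H^1(F,M/L_{X,\tx{der}})$ is injective. It is surjective because $L_{X,\tx{der}}$ has an anisotropic maximal torus, whose $H^2$ vanishes. In this way $H^1(F,M)$ is an abelian group.

The space $\mf{a}=\tx{Lie}(L_X)\cap\mf{p}_\theta$ is central in $\tx{Lie}(L_X)$ and complementary to the tangent space of the orbit of $X$. Up to canonical isomorphism it depends only on $\chi(X)\in\mf{c}(F)$, and it is the same for $G$ and $\check G$. Fix a Haar measure $d\mf{a}$ on it.

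\begin{dfn}
The \emph{orbital integral} of $X$ is
\[ O(X)=\sum_\theta\frac{q^{\dim K_\theta}}{|K_\theta(k)|}\int_{\{X'\in\mf{p}_\theta(\OO)\,|\,X'\cong X\}}|\delta(X')|^{1/2}\,\frac{dX'}{d\mf{a}}. \]
The sum runs over the isomorphism classes of gradings over $\OO$, and $dX'$ gives $\mf{p}_\theta(\OO)$ volume $1$.
\end{dfn}

Each domain of integration is the integral part of at most one $K_\theta(F)$-orbit. Gradings over $\OO$ that become isomorphic over $\bar F$ differ by a $K_\theta$-torsor over $\OO$, so by Lang's theorem at most one term is non-zero. For an involution the measure is invariant, and $O(X)$ is the usual orbital integral of the unit function.

\subsection{Relative position of an element and a pinning}\label{sub:pos}

Fix a relatively regular element $X$ and let $a=\chi(X)$. Since $X$ may be singular in $\mf{g}$, it cannot be compared with the Kostant section directly. We compare its deformations instead.

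A \emph{lift} is a pair $(E,A)$, where $E$ is an equivariant $G$-torsor over $F[[z]]$ and $A\in w\cdot\tx{ad}(E)$ is invariant. Its \emph{leading term} is the value of $A/w$ at $z=0$. A lift descends to a torsor over $\FF$ with a section of its adjoint bundle.

\begin{lem}\label{lem:kos}
There is a relatively regular element $X^*$ with $\chi(X^*)=a$ and the following property. Let $L$ be its centralizer, $\mf{z}$ the center of $\mf{l}$, and $\mf{c}_L$ the Chevalley quotient of $\mf{l}_\tx{der}$. There are a Kostant section $\epsilon_L:\mf{c}_L\to\mf{l}_\tx{der}$ and a compact open neighborhood $\omega\subset\mf{a}(F)$ of $X^*$ such that every lift
\[ A^*=w\xi+u\,\epsilon_L(\eta),\qquad w\xi\in\mf{z}(F[[w]])^+,\quad\xi(0)\in\omega,\quad\eta\in\mf{c}_L(F[[u]]), \]
is isomorphic over $\FF$ to $\epsilon(\chi(A^*))$. The same holds for $\check G$, with the same $a$ and $\omega$.
\end{lem}
\begin{proof}
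Let $\theta'$ be the grading with cocycle $\zeta\mapsto2\rho^\vee(\zeta^{-d/2})$. Fact \ref{fct:reg}(2) shows that $\epsilon(a)\in\mf{p}_{\theta'}$, and that $\epsilon(w\cdot\ba')$ is isomorphic over $\FF$ to the lift $(\theta',w\epsilon(\ba'))$.

Let $\epsilon(a)=X^*+n$ be the Jordan decomposition. Then $n$ is regular nilpotent in $\mf{l}$. Complete it to an $\mf{sl}_2$-triple compatible with the grading. This defines $\epsilon_L$, and a cocharacter $\lambda$ with $\tx{Ad}(\lambda(t))n=t^2n$. Let $\theta^*$ be the twist of $\theta'$ by $\zeta\mapsto\lambda(\zeta^{d/2})$.

In $\theta^*$ the group $\mu$ fixes the triple. It acts on $L_\tx{der}$ by inner automorphisms, because the outer action depends only on $a$ and is trivial for $X$. So it acts trivially, and $(\theta^*,X^*)$ is relatively regular. For $\check G$ the outer action is the dual one, and the same argument applies.

Conjugation by $\lambda(z^{-d/2})$ takes $(\theta^*,A^*)$ to $(\theta',wB)$, where $B=\xi+\epsilon_L(w\cdot\eta)$. For small $\omega$, the element $B$ is regular over all of $F[[z]]$. Its transporter to $\epsilon(\chi(B))$ is thus smooth. At $z=0$ the transporter has an invariant $F$-point when $\xi(0)=X^*$, hence also when $\xi(0)$ is close to $X^*$. That point lifts to $F[[z]]$.
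\end{proof}

The map $\mf{z}\times\mf{c}_L\to\mf{c}$ is \'etale at $X^*$. We take $\omega$ so small that this holds on all of $\omega$ and that $\chi$ is injective on $\omega$. Then $\ba=\chi(A^*)$ determines $(\xi,\eta)$.

Let $\mc{A}_F$ be the set of those $\ba$ for which $\eta(0)$ is regular semi-simple. It is the same for $G$ and $\check G$. For $\ba\in\mc{A}_F$ let $T\subset L$ be the centralizer of $\epsilon_L(\eta(0))$. Then $\bT$ is the centralizer of $A^*$ over $\FF$. The analogous torus $\check T\subset\check L$ is dual to $T$.

Write $Z$ for the center of $L$. An equivariant torsor $P$ over $F$, under $L$ or under $T$, will be called \emph{basic} if $\mu$ acts trivially on $P/Z$.

\begin{lem}\label{lem:lift}\
\begin{enumerate}
\item For $X'\in\omega$, the relatively regular elements with invariant $\chi(X')$ are the twists $X'_P$ of $X'$ by the basic $L$-torsors $P$.
\item For $\ba\in\mc{A}_F$, the lifts $A$ with invariant $\ba$ and relatively regular leading term are classified by the basic $T$-torsors $t$. The leading term is the twist of $\xi(0)$ by $t\times^TL$. The automorphism group is the N\'eron model of $\bT$ over $F[[u]]$, and $\tx{inv}(\tx{pin},A)=\mathbf{t}$.
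\end{enumerate}
\end{lem}
\begin{proof}
In (1), $P$ is the transporter from $X'$ to the given element.

For (2), let $\mf{l}'$ be the centralizer of the leading term, which acts invertibly on $\mf{g}/\mf{l}'$. Successive conjugations move $A$ into $\mf{l}'[[z]]$. Since $\mu$ acts trivially on $\mf{l}'_\tx{der}$, we get $A=w\xi'+uY$ with $\xi'$ central and $Y\in\mf{l}'_\tx{der}[[u]]$. By the \'etaleness noted above, $\xi'=\xi$ and $Y$ has invariant $\eta$. So $Y$ is regular semi-simple over all of $F[[u]]$. The isomorphisms from $A^*$ to $A$ therefore form a torsor under the centralizer of $\epsilon_L(\eta)$ in $L$. This is a torus over $F[[z]]$, isomorphic to the constant torus $T$. The last claim follows from Lemma \ref{lem:kos}.
\end{proof}

\subsection{Transfer factors}

Let $X$ and $\check X$ be relatively regular elements for $G$ and $\check G$ with the same invariant $a$. We call them \emph{partners}. Let $P$ and $\check P$ be the corresponding basic torsors.

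\begin{cns}
Choose $\ba\in\mc{A}_F$ such that $P$ and $\check P$ have reductions $t$ and $\check t$ to $T$ and $\check T$. Define
\[ \Delta(X,\check X)=\<\mathbf{t},\check{\mathbf{t}}\>. \]
Reductions exist whenever $T/Z$ is anisotropic, because elliptic tori transfer to all inner forms \cite[\S10]{Kot86} and $\mu$ acts trivially on $P/T$ and $\check P/\check T$. By Lemma \ref{lem:lift} this is the formula given in the introduction.
\end{cns}

\begin{lem}\label{lem:indep}
The value $\Delta(X,\check X)$ is independent of $\ba$, $t$, and $\check t$.
\end{lem}
\begin{proof}
Consider two choices, indexed by $1$ and $2$. Let $S$ be the fiber product of $T_1$ and $T_2$ over $L/L_\tx{der}$, which is a torus. The fiber product $s$ of $t_1$ and $t_2$ over $P/L_\tx{der}$ is an equivariant $S$-torsor. Define $\check S$ and $\check s$ likewise. The ratio of the two values is the pairing of $\mathbf{s}$ and $\check{\mathbf{s}}$ for the form $\<-,-\>_2-\<-,-\>_1$ on $X_*(S)\times X_*(\check S)$.

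This form kills the diagonal copies of $X_*(Z)$ and $X_*(\check Z)$. We may therefore pass to $S/Z$ and $\check S/\check Z$. The group $\mu$ acts trivially on these tori. It also acts trivially on $s/Z$: if $\zeta p_1=p_1y$ with $y\in Z$, and $p_2\in p_1L_\tx{der}$, then $\zeta p_2=p_2y$. The same holds for $\check s/\check Z$. Both classes are thus inflated from $F$. Their pairing vanishes because $F$ has cohomological dimension $2$.
\end{proof}

We need to recognize stable conjugacy in terms of torsors. For a basic torsor $P$ under $S=L$ or $S=T$, the rule $\zeta p=p\,y_p(\zeta)$ defines a map $y:P\to Z^1(\mu,Z)$. We call $(P/S^+,y)$ the \emph{type} of $P$, and $(P/S^{+\circ},y)$ its \emph{fine type}. The groups
\[ S/S^+=Z/Z^+,\qquad S/S^{+\circ}=Z/Z^{+\circ}Z(L_\tx{der}) \]
do not depend on $S$. So the isomorphism classes of types, and of fine types, form abelian groups that do not depend on $S$. Two basic torsors have the same type exactly when they differ by a twist under $S^+$. They have the same fine type exactly when they differ by a twist under $S^{+\circ}$.

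For $\ba\in\mc{A}_F$ set $H=H^1(F,T^+)$, and let $\check H$ be the image of $H^1(F,\check T^{+\circ})$ in $H^1(F,\check T^+)$. Let $\mc{C}$ be the set of classes of basic $T$-torsors with the type of $P$. Let $\check{\mc{C}}$ be the set of classes of basic $\check T$-torsors with the fine type of $\check P$. Each is empty or a coset of $H$, respectively $\check H$. Write $H^1(F,\check M)^\circ$ for the image of $H^1(F,\check M^\circ)$ in $H^1(F,\check M)$.

\begin{lem}\label{lem:kappa}\
\begin{enumerate}
\item There are characters $\kappa$ of $H^1(F,M)$ and $\check\kappa$ of $H^1(F,\check M)^\circ$ such that
\[ \Delta(X_b,\check X_c)=\Delta(X,\check X)\,\kappa(b)\,\check\kappa(c). \]
\item If $\check{\mc{C}}$ is empty, then $\kappa$ is non-trivial on $\ker(H\to H^1(\FF,\bT))$. If $\mc{C}$ is empty, then $\check\kappa$ is non-trivial on $\ker(\check H\to H^1(\FF,\check\bT))$.
\end{enumerate}
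\end{lem}
\begin{proof}
(1) Choose $T_1$ with $T_1/Z$ anisotropic, and reductions $t_1,\check t_1$. Then $H^2(F,T_1\cap L_\tx{der})=0$, so $H_1\to H^1(F,M)$ is surjective. Likewise $\check H_1\to H^1(F,\check M)^\circ$ is surjective. The claim follows from Lemma \ref{lem:indep} and the orthogonality of $H_1$ and $\check H_1$ in Proposition \ref{pro:rec}(1). On these groups $\kappa=\<-,\check{\mathbf{t}}_1\>$ and $\check\kappa=\<\mathbf{t}_1,-\>$.

(2) Write $T_2=T$ and suppose that $\kappa$ is trivial on the kernel. Then it is given on $H$ by some $\beta\in H^1(\FF,\check\bT_2)$. The torus $S$ of Lemma \ref{lem:indep} is dual to $S'=(\check T_1\times\check T_2)/\check Z$ under $\<-,-\>_2-\<-,-\>_1$. The two projections $S^+\to L^+/L_\tx{der}$ coincide. Hence the class $(\check{\mathbf{t}}_1,\beta)\in H^1(\FF,\mathbf{S}')$ annihilates $H^1(F,S^+)$. By Proposition \ref{pro:rec}(1) it comes from some $c\in H^1(F,S'^{+\circ})$.

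The images of $c$ and $\check t_1$ in $H^1(F,\check T_1/\check Z)$ agree over $\FF$, hence over $F$. The kernel of $S'\to\check T_1/\check Z$ is $\check T_2$. Therefore $c$ is the image of a pair $(\check t_1,\check t_2)$, for an equivariant $\check T_2$-torsor $\check t_2$. Projecting to $\check T_2/\check Z$ shows that $\check t_2$ is basic.

Fine types are also defined for $S'$, with $\check Z$ embedded through the second factor, and they form the same group. The fine type of $c$ is trivial. It is also the difference of the fine types of $\check t_2$ and $\check t_1$. So $\check t_2\in\check{\mc{C}}$.

For the second claim, exchange the roles of $G$ and $\check G$ and use types in place of fine types.
\end{proof}

\subsection{The fundamental lemma}

\begin{thm}\label{thm:main}
Let $X$ be a relatively regular element for $G$, with stabilizer $M$.
\begin{enumerate}
\item For every partner $\check X$, with the characters $\kappa$ and $\check\kappa$ of Lemma \ref{lem:kappa},
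\[ \Delta(X,\check X)\sum_{b\in H^1(F,M)}\kappa(b)\,O(X_b)=|\pi_0(\check M)(F)|\sum_{c\in H^1(F,\check M)^\circ}\check\kappa(c)^{-1}\,O(\check X_c). \]
\item If a character $\kappa$ of $H^1(F,M)$ arises from no partner, then $\sum_b\kappa(b)O(X_b)=0$.
\end{enumerate}
\end{thm}

The character $\check\kappa$ is trivial if $X$ is stably conjugate to $X^*$. This is automatic when $M$ has finite center, for then $H^1(\mu,Z_{\bar F})=0$.

\begin{exa}
Consider $E_8/E_7A_1$, where $\mf{p}$ has dimension $112$. Here $M^\circ$ is a form of $\tx{Spin}_8$ and $\pi_0(M)$ has order $4$. The partners of $X$ are its stable conjugates. The theorem says that the function $b\mapsto O(X^*_b)$ on $H^1(F,\pi_0(M))$ is its own Fourier transform with respect to the kernel $\Delta/|\pi_0(M)(F)|$.
\end{exa}

\begin{exa}\label{exa:so}
Consider $\tx{SO}_{r+s}/\tx{S}(\tx{O}_r\times\tx{O}_s)$ with $r>s$ and $r+s$ odd, and disregard central factors. Partners lie in the tangent space of $\tx{Sp}_{2s}/\tx{GL}_s$, which consists of pairs $(x,y)$ of symmetric matrices. The weight is $|\det x|^{(r-s-1)/2}$. It is invariant only in the split case $r=s+1$. For $s=1$ and $r=2n$, both sides can be computed by hand. They are multiples of $\sum q^{i(1-n)}$, summed over the $i$ of fixed parity with $0\le i\le\tx{val}(xy)$.
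\end{exa}

\section{Orbital integrals as averages of class numbers}

\subsection{The space of deformations}

We keep the notation of \S\ref{sub:pos}. The orbit map $K_\theta/M\times\mf{a}\to\mf{p}_\theta$ is finite \'etale over the relatively regular locus. We may thus shrink $\omega$ so that each $O(X'_P)$ is constant in $X'\in\omega$, for both $G$ and $\check G$.

Choose coordinates on $\mf{c}$ in which $\theta_0$ acts linearly. Then $\bc=\mf{c}(\OO[[w]])^+$ is a free $R$-module. Set $\mc{A}=\mc{A}_F\cap\bc$.

In the \'etale coordinates given by $\mf{z}\times\mf{c}_L$, the arc $w^{-1}\cdot\ba$ is $(\xi,w\cdot\eta)$. So $\mc{A}_F$ is the preimage of an $F$-analytic submanifold of a space of finite jets. Its tangent space at $\ba$ is the $F[[u]]$-lattice obtained by applying $d\chi$ to the invariants in $w\cdot\tx{Lie}(T)[[w]]$. Let $\bc^\ba$ be the intersection of this tangent space with $\bc$. It is a reflexive, hence free, $R$-module.

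Partition $\mc{A}$ into countably many open pieces, each with a chart $\pi:\bc\to\bc'$ that forgets finitely many Taylor coefficients. Let $\nu(\ba)=[\bc':\pi(\bc^\ba)]$. Define $d\ba$ as $\nu$ times the pull-back of the Haar probability measure of $\bc'$. This measure is the same for $G$ and $\check G$.

Call $\ba\in\mc{A}$ \emph{transversal} if its discriminant has only simple zeros on $V$. Locally $\mc{A}$ is stable under translation by $u^N\bc$ for large $N$. By Lemma \ref{lem:bertini}, almost every $\ba$ is transversal.

\begin{lem}\label{lem:models}
Let $\ba$ be transversal. Over $V$, every element with invariant $\ba$ is regular, and the groups $J_\ba$ and $\check J_\ba$ are restrictions of dual models.
\end{lem}
\begin{proof}
At a simple zero of the discriminant the semi-simple part has a centralizer of semi-simple rank one, say with root $\alpha$. An element of $\mf{sl}_2$ whose determinant has a simple zero does not vanish there. This gives regularity.

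The pull-back of $\mf{t}\to\mf{c}$ along $\ba$ is regular. By Fact \ref{fct:reg}(4), $J_\ba$ is therefore open in the N\'eron model. The component group of the latter is that of the fixed group of the reflection $s_\alpha$. If $\alpha\in2X^*$, it has order $2$ and $J_\ba$ has the full fiber. If $\alpha^\vee\in2X_*$, it has order $2$ and $J_\ba$ has connected fiber. In all other cases it is trivial. Duality exchanges the first two cases.
\end{proof}

Let $\mc{J}$ and $\check{\mc{J}}$ be the extensions of $J_\ba$ and $\check J_\ba$ to $U$ with full fiber at $o$. Then $\mc{J}^\dagger\subset\check{\mc{J}}$ is the extension with connected fiber at $o$.

For a grading $\theta$ over $\OO$ set
\[ \bg_{\ge i}=\prod_{j\ge i}\mf{g}_jz^j,\qquad\mc{V}=\bg_{\ge d},\qquad\mc{K}=\tx{Aut}(\theta_{\OO[[z]]}). \]
The group $\mc{K}$ consists of the $R$-points of a smooth affine $R$-group $\mc{G}$ with Lie algebra $\bg_{\ge0}$. The fiber $\mc{G}_k$ is an extension of $K_{\theta,k}$ by a connected unipotent group. Hence
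\[ \tx{vol}(\mc{K}):=q^{-\dim G}|\mc{G}(k)|=q^{-\dim K_\theta}|K_\theta(k)|. \]

Let $\ba$ be transversal and let $t$ be a basic $T$-torsor. Count the $\mc{K}$-orbits in $\mc{V}$, for all $\theta$, whose associated lift has invariant $\ba$ and class $t$. Define $n_\ba(t)$ as this number divided by $\tx{vol}(\mc{J})$. Let $I$ be the image of $H^1(V,\mc{J})$ in $H^1(\FF,\bT)$. Define $\check n_\ba$ and $\check I$ in the same way from $\check G$ and $\check{\mc{J}}$.

\begin{lem}\label{lem:count}
The number $n_\ba(t)$ is zero unless $\mathbf{t}\in I$. For $\mathbf{t}\in I$ it is positive and independent of $t$. Moreover
\[ \sum_{b\in H}n_\ba(b)=h(\mc{J}),\qquad|\pi_0(\check M)(F)|\sum_{c\in\check H}\check n_\ba(c)=h(\mc{J}^\dagger). \]
\end{lem}
\begin{proof}
The orbits are the isomorphism classes of pairs $(E,A)$, with $E$ an equivariant $G$-torsor over $\OO[[z]]$ and $A\in w\cdot\tx{ad}(E)$ invariant. On a regular scheme of dimension two, torsors under a reductive group extend uniquely across closed points \cite[Theorem 6.13]{CTS}. So do morphisms and sections. We may therefore remove the closed point.

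The pair is then glued from its restrictions to $V$ and to $F[[z]]$. Apply Fact \ref{fct:reg}(3) and Lemma \ref{lem:models} to the first, and Lemma \ref{lem:lift} to the second. The pair becomes a triple: a $\mc{J}$-torsor on $V$, a basic $T$-torsor pulled back to $F[[z]]$, and an isomorphism between the two over $\FF$.

The classes of triples form a group, on which $t$ is a homomorphism. Its image is $\{t\,|\,\mathbf{t}\in I\}$, which proves the first assertions. The triples with $t\in H$ are the $\mc{J}$-torsors on $U$, which gives the first formula. The second follows from the cohomology sequence of $\mc{J}^\dagger\subset\check{\mc{J}}$. The quotient is $\pi_0(\check T^+)=\pi_0(\check M)$, supported at $o$.
\end{proof}

\subsection{The Jacobian}

Let $A\in\mc{V}$ have relatively regular leading term $X'$ and transversal invariant $\ba\in\mc{A}$. Let $\mf{j}$ be the Lie algebra of the $R$-group $\mc{N}$ attached to $\ba$. Consider the complex of free $R$-modules
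\[ C:\qquad\mf{j}\longrightarrow\bg_{\ge0}\xrightarrow{\ \tx{ad}\,A\ }\bg_{\ge d}\xrightarrow{\ d\chi\ }\bc^\ba \]
in degrees $-1,0,1,2$.

\begin{lem}\label{lem:pf}
The cohomology of $C$ is finite and lies in degrees $1$ and $2$. We have
\[ |H^1(C)|/|H^2(C)|=|\delta(X')|^{1/2}. \]
\end{lem}
\begin{proof}
Over $V$ the complex is exact, because $A$ is regular. Over $F[[u]]$ write $A=w\xi+uY$ as in the proof of Lemma \ref{lem:lift}. On the complement of $\mf{l}'$, the middle map is an isomorphism. On $\mf{l}'_\tx{der}$ it is the map
\[ u\,\tx{ad}\,Y:\mf{l}'_\tx{der}[[u]]\to u\,\mf{l}'_\tx{der}[[u]], \]
whose kernel and cokernel are given by the centralizer of $Y$. So $C$ is exact at $o$ too. Its cohomology is therefore finite, and it vanishes in degrees $\le0$ by reflexivity.

Now dualize $C$ into $uR$, using the invariant pairing. The dual of $\bg_{\ge i}$ is $\bg_{>-i}$. We obtain a complex $C'$, again placed in degrees $-1,\dots,2$, whose middle map is $\tx{ad}\,A:\bg_{>-d}\to\bg_{>0}$. Its outer terms are the kernel and the reflexive hull of the cokernel of this map. They agree with those of $C$, because $\mf{l}'$ lies in degrees divisible by $d$.

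Thus $C\subset C'$, and the quotient is $\bg_{>-d}/\bg_{\ge0}\to\bg_{>0}/\bg_{\ge d}$. This is a block triangular map of free $\OO$-modules with determinant $\delta(X')$. Writing $e=\tx{length}\,H^1-\tx{length}\,H^2$, we get $e(C')=e(C)+\tx{val}\,\delta(X')$.

On the other hand $H^i(C')=\tx{Ext}^2_R(H^{3-i}(C),R)$, and $\tx{Ext}^2_R(-,R)$ preserves finite lengths. So $e(C')=-e(C)$, and the formula follows.
\end{proof}

Let $\mc{V}_n=\mf{m}^n\mc{V}$, let $\mc{K}_n$ be the kernel of $\mc{G}(R)\to\mc{G}(R/\mf{m}^n)$, and let $\Omega_n=\mc{K}\cdot(A+\mc{V}_n)$. We give $\mc{V}$ and $\bc'$ their Haar probability measures.

\begin{lem}\label{lem:jac}
For all large $n$, the map $\pi\chi$ is a bijection from $\Omega_n/\mc{K}$ onto the compact open set $\pi\ba+\pi d\chi(\mc{V}_n)$, and
\[ \frac{\nu(\ba)\,\tx{vol}(\pi\chi(\Omega_n))}{\tx{vol}(\mc{J})}=\frac{|\delta(X')|^{1/2}\,\tx{vol}(\Omega_n)}{\tx{vol}(\mc{K})}. \]
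\end{lem}
\begin{proof}
Filter $\bc'$ by the images of the $\mf{m}^s\bc$. By Lemma \ref{lem:pf} and the Artin--Rees lemma there is a constant $c$ such that the following holds for all $s\ge c$. Every cycle in $\mf{m}^sC$ is the boundary of an element of $\mf{m}^{s-c}C$, and every element of $\bc'$ of filtration $s$ lies in $\pi d\chi(\mc{V}_{s-c})$. For the latter, note that on $\bc^\ba$ the forgotten coefficients are linear forms in finitely many of the others. Let $n$ be large compared with $c$.

\emph{The image.} If $A'\in A+\mc{V}_n$ and $x\in\mc{V}_s$ with $s\ge n$, then
\[ \chi(A'+x)\equiv\chi(A')+d\chi(x)\pmod{\mf{m}^{n+s}}, \]
where $d\chi$ is still taken at $A$. Newton's method shows that the image is as claimed.

\emph{The fibers.} Suppose that $\pi\chi(A'+x)=\pi\chi(A')$. Then $\pi d\chi(x)$ has filtration $n+s$. Hence $x\equiv[y,A]$ modulo $\mc{V}_{n+s-c}$ for some $y\in\mf{m}^{s-c}C^0$. Choose $g\in\mc{K}_{s-c}$ with $g\equiv1+y$ modulo $\mf{m}^{2(s-c)}$. Then $gA'\equiv A'+x$ modulo $\mc{V}_{s+1}$. Iterating, we find that $A'$ and $A'+x$ are conjugate under $\mc{K}_m$, where $m=n-c$.

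\emph{The volumes.} Let $S\subset\mc{K}$ be the stabilizer of $A+\mc{V}_n$, and let $\mf{s}=\{y\in C^0\,|\,[y,A]\in\mc{V}_n\}$. The centralizer of $A$ in $\mc{K}$ is $\mc{J}(U)$. By the previous step and the choice of $c$,
\[ S=\mc{J}(U)\cdot(S\cap\mc{K}_m),\qquad\mf{s}=\mf{j}+(\mf{s}\cap\mf{m}^mC^0). \]
Since $2m\ge n$, the group $(S\cap\mc{K}_m)/\mc{K}_n$ is identified with its linear analog.

We claim that $\mc{J}(U)\cap\mc{K}_m$ is linear in the same sense. The homomorphism $\mc{N}^\circ_U\to\mc{G}$ extends over $R$, because $\mc{G}$ is affine and the missing locus has codimension two. Write $\mc{N}_s$ for the congruence subgroups of $\mc{N}(R)$. By compactness, $\mc{J}(U)\cap\mc{K}_m\subset\mc{N}_{c+1}$ for large $m$. Comparing with the tangent map shows that an element of $\mc{N}_s\cap\mc{K}_m$ lies in $\mc{N}_{\min(2s,m)-c}$. So $\mc{J}(U)\cap\mc{K}_m$ lies between $\mc{N}_m$ and $\mc{N}_{m-c}$. In that range the homomorphism agrees with its tangent map modulo $\mf{m}^m$, which proves the claim.

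It follows that
\[ [\mc{K}:S]=\frac{\tx{vol}(\mc{K})}{\tx{vol}(\mc{J})}\,[C^0:\mf{s}]. \]
Let $B^1\subset Z^1\subset\mc{V}$ be the boundaries and cycles of $C$. We obtain
\[ \tx{vol}(\Omega_n)=\frac{\tx{vol}(\mc{K})}{\tx{vol}(\mc{J})\,[\mc{V}:B^1+\mc{V}_n]},\qquad\nu(\ba)\,\tx{vol}(\pi\chi(\Omega_n))=\frac{1}{|H^2(C)|\,[\mc{V}:Z^1+\mc{V}_n]}. \]
Finally $Z^1\cap\mc{V}_n\subset B^1$, so $[Z^1+\mc{V}_n:B^1+\mc{V}_n]=|H^1(C)|$. Lemma \ref{lem:pf} completes the proof.
\end{proof}

\begin{pro}\label{pro:avg}
For every basic $L$-torsor $P$,
\[ \tx{vol}(\omega)\,O(X^*_P)=\int_{\mc{A}}\ \sum_{t\times^TL\cong P}n_\ba(t)\ d\ba. \]
The same formula holds for $\check G$.
\end{pro}
\begin{proof}
The left side equals $\sum_\theta\tx{vol}(\mc{K})^{-1}\int|\delta|^{1/2}\,dA$. Here $\delta$ is evaluated at the leading term of $A$, and the integral is over the open set of $A\in\mc{V}$ whose leading term is isomorphic to $X'_P$ for some $X'\in\omega$.

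Almost all such $A$ have $\chi(A)\in\mc{A}$, as one sees by varying the coefficient of $u$. Almost all have transversal invariant, by Lemma \ref{lem:bertini}. The transversal ones are covered by countably many disjoint sets $\Omega_n$ as in Lemma \ref{lem:jac}, since any two such sets are nested or disjoint.

Each quotient $\Omega_n/\mc{K}$ carries two measures, one from $\mc{V}$ and one from $\bc'$. The sets $\Omega_{n'}$ with $n'\ge n$ form a sequence of finite partitions generating its topology. Along this sequence the ratio of the two measures converges at every transversal point, to the finite non-zero limit given by Lemma \ref{lem:jac}. By the martingale convergence theorem this limit is the Radon--Nikodym derivative. Summing over the sets $\Omega_n$ counts each orbit above a transversal $\ba$ once, with weight $1/\tx{vol}(\mc{J})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

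(1) By Proposition \ref{pro:avg} it is enough to prove, for each transversal $\ba$, that
\begin{equation}\label{eq:pt}
\sum_{t\in\mc{C}}\Delta(X_t,\check X)\,n_\ba(t)=|\pi_0(\check M)(F)|\sum_{\check t\in\check{\mc{C}}}\frac{\Delta(X,\check X)}{\Delta(X,\check X_{\check t})}\,\check n_\ba(\check t).
\end{equation}
Here $X_t$ is the twist of $X^*$ by $t\times^TL$, and similarly for $\check X_{\check t}$.

Suppose that $\check{\mc{C}}$ is empty. The number $n_\ba(t)$ depends only on $\mathbf{t}$, so the left side vanishes by Lemma \ref{lem:kappa}(2). In the same way both sides vanish if $\mc{C}$ is empty.

Suppose that both sets are non-empty. By Lemma \ref{lem:kappa}(1), the validity of \eqref{eq:pt} is unchanged if we replace $X$ and $\check X$ by $X_{t_0}$ and $\check X_{\check t_0}$, for any $t_0\in\mc{C}$ and $\check t_0\in\check{\mc{C}}$. By Lemma \ref{lem:indep} the identity then reads
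\[ \sum_{b\in H}\<\mathbf{t}_0+\mathbf{b},\check{\mathbf{t}}_0\>\,n_\ba(t_0+b)=|\pi_0(\check M)(F)|\sum_{\check b\in\check H}\<\mathbf{t}_0,\check{\mathbf{b}}\>^{-1}\,\check n_\ba(\check t_0+\check b). \]
Let $\mathbf{H}$ and $\check{\mathbf{H}}$ be the images of $H$ and $\check H$ over $\FF$. Proposition \ref{pro:rec} and Lemma \ref{lem:models} give $\mathbf{H}^\perp=\check{\mathbf{H}}$ and $I^\perp=\check I$. By Lemma \ref{lem:count}, the left side is zero unless
\[ \mathbf{t}_0\in I+\mathbf{H}\qquad\text{and}\qquad\check{\mathbf{t}}_0\in(I\cap\mathbf{H})^\perp=\check I+\check{\mathbf{H}}. \]
The same is true of the right side. If both conditions hold, we can choose $t_0$ and $\check t_0$ with $\mathbf{t}_0\in I$ and $\check{\mathbf{t}}_0\in\check I$. The pairings in all non-zero terms are then trivial. By Lemma \ref{lem:count} the two sides are $h(\mc{J})$ and $h(\mc{J}^\dagger)$. These are equal by Proposition \ref{pro:class}.

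(2) Choose $\ba\in\mc{A}_F$ with $T/Z$ anisotropic. Then $H\to H^1(F,M)$ is surjective, and we regard $\kappa$ as a character of $H$.

Suppose first that $\kappa(b)\neq1$ for some $b\in H$ with $\mathbf{b}=0$. A trivialization of $\mathbf{b}$ has a valuation over $F((z))$. This is a rational cocharacter $\lambda$ of $T^+$, and $b$ is the equivariant torsor defined by $\lambda^{\pm1}|_\mu$. Since $T/Z$ is anisotropic, $\lambda$ takes values in $Z$. The resulting equivariant $Z$-torsor is trivial over $\FF$. It has trivial type, so it is a class $b_Z\in H^1(F,Z^+)$.

Twisting by $b_Z$ preserves $n_{\ba'}$ for every transversal $\ba'$. By Proposition \ref{pro:avg} it preserves orbital integrals. It multiplies $\kappa$ by $\kappa(b)\neq1$, so the $\kappa$-orbital integral vanishes.

Otherwise $\kappa=\<-,\beta\>$ for some $\beta\in H^1(\FF,\check\bT)$, because \eqref{eq:pair} is perfect. Over $\bar F\otimes_FF((w))$ the torsor $\beta$ is trivial, and its extensions across $w=0$ form a torsor under $X_*(\check T)$. The obstruction to choosing one invariantly is killed by $|\Gamma|$, hence by adjoining $z=w^{1/d}$. Thus $\beta=\check{\mathbf{t}}$ for an equivariant $\check T$-torsor $\check t$ over $F$.

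The character $\kappa$ is trivial on $H^1(F,T\cap L_\tx{der})$, and the dual of $T\cap L_\tx{der}$ is $\check T/\check Z$. By Proposition \ref{pro:rec}(1), $\check t/\check Z$ is isomorphic over $\FF$ to a torsor with trivial action of $\mu$. The isomorphism extends across $z=0$, because $\check T/\check Z$ is anisotropic. Hence $\check t$ is basic, and $\check X_{\check t}$ is a partner of $X$ that gives rise to $\kappa$.\qed

\appendix

\section{A Bertini theorem for power series}

\subsection{Square-free values}

\begin{lem}\label{lem:bertini}
Let $f\in\OO[u^{\pm1}][y_1,\dots,y_n]$. Assume that in every fiber over $\OO[u^{\pm1}]$, $f$ is non-zero and defines a geometrically reduced scheme. Then, for almost all $y\in R^n$, the function $f(y)$ has only simple zeros on $V$.
\end{lem}
\begin{proof}
The zero set of a non-zero polynomial on $k[[u]]^n$ has measure zero. So $f(y)$ is almost surely a unit at $(\varpi)$.

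Every other closed point of $V$ is given by a generator $t$ of a finite extension $E/F$, with $0<|t|<1$. There are countably many $E$; fix one, of degree $e$. At a multiple zero, the triple $(t,y(t),y'(t))$ lies in the $E$-variety
\[ f=0,\qquad\partial_uf+\textstyle\sum_i\partial_{y_i}f\cdot y_i'=0. \]
By reducedness this variety has dimension at most $2n-1$.

Fix the Taylor coefficients of $y$ in degrees $\ge2e$. The remaining ones range over an open subset of $F^{2ne}$. By interpolation they are $F$-analytic functions of the triple. The exceptional set is thus an analytic image of a finite union of manifolds of dimension at most $(2n-1)e$, and has measure zero.
\end{proof}

We have applied this lemma to the discriminant on $\mc{V}$, and on cosets of $u^N\bc$. After adjoining $z$ and inverting it, these become the affine spaces $\mf{g}$ and $\mf{c}$. The hypothesis therefore follows from Fact \ref{fct:reg}(1).

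\end{document}
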